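# Toroidalization of morphisms in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every dominant morphism of smooth varieties over an algebraically closed field of characteristic zero becomes toroidal after finitely many blowups with smooth centers in the source and the target. This settles the toroidalization conjecture, including its strong form, in which all centers lie in a prescribed boundary. The conjecture was known when the target is a curve or the source has dimension at most three. As consequences, strong factorization of birational maps by weighted blowups holds in every dimension, and ordinary strong factorization reduces to Oda's conjecture on fans.

## 1. Introduction

We work over an algebraically closed field $k$ of characteristic zero. Points are closed points.

A *pair* is a smooth separated $k$-scheme $X$ of finite type with a reduced simple normal crossings divisor $\partial X$. We put $X^\circ=X\setminus\partial X$ and write $\Omega_X$ for $\Omega^1_X(\log\partial X)$. A *morphism of pairs* $f:X\to Y$ sends $X^\circ$ into $Y^\circ$. It is *log smooth* if $f^*\Omega_Y\to\Omega_X$ is injective on every fiber. In characteristic zero this means that $f$ is toroidal [Ka, Theorem 3.5], so $f$ is given by monomials in étale coordinates.

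A *tower* is a finite composite of blowups of smooth, irreducible, nowhere dense centers having normal crossings with the boundary. The new boundary is the preimage of the old boundary and the center. Blowing up a divisor therefore only enlarges the boundary. In a *boundary tower*, every center lies in the boundary.

**Theorem A (toroidalization).** *Let $X,Y$ be irreducible pairs and $f:X\to Y$ a dominant morphism of the underlying varieties. There are towers $X'\to X$ and $Y'\to Y$ such that $f$ induces a log smooth morphism $f':X'\to Y'$.*

Discarding the components of $\partial X'$ that do not lie over $\partial Y'$ preserves log smoothness. So one may also take $\partial X'=f'^{-1}(\partial Y')$.

**Theorem B (strong toroidalization).** *If moreover $\partial X=f^{-1}(\partial Y)$ and $f$ is smooth on $X^\circ$, both towers can be taken to be boundary towers.*

**Corollary C.** *Let $X\dashrightarrow Y$ be a birational map of smooth complete varieties that is an isomorphism on a dense open set $U$.*

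1. *There is a variety obtained from each of $X$ and $Y$ by blowups with smooth centers, followed by weighted blowups of strata of simplicial toroidal embeddings. All centers avoid $U$.*
2. *If Oda's conjecture holds in lattices of all ranks, then ordinary blowups with smooth centers suffice.*

Here a weighted blowup of a stratum is the modification given by a star subdivision. Oda's conjecture says that two smooth fans with the same support have a common refinement obtained from each by ordinary star subdivisions.

### Previous results

The problem is posed in [AMR, Conjecture 0.2] and [AKMW, Problem 6.2.1]. The strong form is formulated in [C4].

- For $Y$ a curve, it follows from Hironaka's theorem [Hi].
- For surfaces, it is due to Akbulut–King [AkK] and Cutkosky–Piltant [CP].
- For $\dim X=3$, it is due to Cutkosky [C2, C3].
- For $\dim X\ge4$ and $\dim Y\ge2$, it was open even for birational morphisms. Special classes are treated in [CK, Ah].

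Two weaker statements were known in all dimensions. Monomialization by *local* blowups is due to Cutkosky [C1] and Belotto da Silva–Bierstone [BB]. Toroidalization by more general *modifications* is due to Abramovich–Karu [AK] and Abramovich–Temkin–Włodarczyk [ATW].

Adiprasito–Pak [AP] proved weighted strong factorization for toric varieties. Tschinkel–Zhang [TZ] recently proved Oda's conjecture in dimension three, which gives strong factorization for projective threefolds. We do not prove Oda's conjecture, and we make no claim that our towers are functorial.

### Method

We make the coordinates of $Y$ log smooth one at a time. This requires a resolution theorem for ideals and closed 1-forms relative to a base (Theorem 6.2).

The relative algorithm of [ATW] blows up fractional centers $(x_1,\dots,x_r,m^{1/d})$, with $m$ a monomial, and so produces stacks. We blow up only ordinary ideals $(x_1,\dots,x_r,m)$. Such a blowup can raise the logarithmic order. For example, with boundary $t=0$, blowing up $(x,t)$ turns $x^2+ty^N$ into $t(tx'^2+y^N)$.

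The key point, Lemma 5.2, is that the order does not rise if certain coefficient objects along the center have been resolved first. They can be resolved using centers with larger $r$, which gives a descending induction on $r$.

Relative logarithmic derivations, centers of the form $(x,m)$, and monomialization by base change come from [ATW]. Induction on the target coordinates and preparation of coefficients occur locally in [C1, BB]. Preparing a center by smaller centers goes back to [Hi]. Our gluing argument adapts Włodarczyk's [W].

## 2. Thick centers and base change

### Monomials

A *monomial* at a point is a unit times a product of integer powers of local equations of boundary components. An ideal is:

- *monomial* if it is locally generated by monomials;
- *resolved* if it is locally zero or generated by one monomial;
- a *boundary ideal* if its zero set lies in the boundary.

Every factor of an invertible monomial ideal is invertible monomial. We use the same letter for an invertible ideal and a local generator. A tower is *toroidal* if its centers are strata. We use three standard facts.

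**(H)** An ideal that is nonzero on each component becomes invertible monomial after a tower with centers over its zero set [Hi; Ko, Chapter 3].

**(T)** Finitely many monomials become locally totally ordered by divisibility after a toroidal tower [Go]. In particular, monomial ideals become resolved. This applies also to monomials given on open subsets, since their divisors extend by closure.

**(L)** For every tower $Y'\to Y$ there is a generically nonzero ideal $\mathfrak a$ on $Y$ with the following property. Any morphism $P\to Y$ from a pair, with $\mathfrak a\mathcal O_P$ invertible monomial, lifts to a morphism of pairs $P\to Y'$. For a boundary tower, $\mathfrak a$ can be taken to be a boundary ideal.

For (L), write the tower as a single blowup [St, Tag 080B] and multiply its ideal by the ideal of $Y\setminus Y'^\circ$.

Suppose a blowup $\pi$ in a tower has center $(x_1,\dots,x_r,u_1,\dots,u_s)$, where the $u_j$ are boundary equations and the $x_i$ are further coordinates. Let $e$ be the exceptional ideal. The usual charts show that
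$$\Omega_{X'}=\pi^*\Omega_X+\sum_i\mathcal O_{X'}\,dx_i/e.\tag{1}$$

### Thick centers

Fix a log smooth morphism $X\to B$, with $B$ irreducible and $X$ possibly disconnected. Put $\Omega=\Omega_{X/B}$. Its dual $\mathcal D$ consists of the derivations that kill $k(B)$ and preserve every boundary component.

Functions $x=(x_1,\dots,x_r)$ vanishing at $p$ are *independent* if the $dx_i$ are linearly independent in $\Omega\otimes k(p)$. Together with the boundary equations, they are then part of a coordinate system. Near $p$, the scheme $V(x)$ is a pair, log smooth over $B$. A *submanifold* is a locally closed subscheme that is locally of this form.

A *thick center of rank $r\ge1$* is an ideal $S$ which, near each point of $V(S)$, equals $(x_1,\dots,x_r,m)$. Here the $x_i$ are independent, and $m$ is a regular monomial or $0$. When the base is a point we call $S$ *absolute*. Every thick center is also an absolute one.

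**Lemma 2.1.** *For every thick center $S$ there is a tower $\pi:X'\to X$ with centers over $V(S)$, called the blowup of $S$, with the following properties.*

*(a) The ideal $e=S\mathcal O_{X'}$ is invertible monomial, and (1) holds for every local presentation $S=(x,m)$. In particular, $X'\to B$ is log smooth and (1) holds for relative forms.*

*(b) If $P\to X$ is a morphism of pairs with $S\mathcal O_P$ invertible monomial, then it lifts to a morphism of pairs into $X'$ after a toroidal tower on $P$.*

*Proof.* Each irreducible component of $V(S)$ is locally $V(x)$ if $m=0$, and otherwise $V(x,u)$ for a boundary equation $u$ dividing $m$. It is smooth, because different branches $V(x,u)$ lie in different boundary components.

Blow up one component, with exceptional ideal $e_1$. Then $S\mathcal O=e_1S_1$, where $S_1=(x/e_1,m/e_1)$ is again a thick center. The sum of the multiplicities of the components of its zero scheme has dropped by one. Repeat until the residual ideal is $(1)$.

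Formula (1) for the composite follows by induction from $d(x/e)=dx/e-(x/e)\,d\log e$. Take a basis of $\Omega_X$ containing the $dx_i$ and a basis of $\Omega_B$. Dividing the $dx_i$ by $e$ gives a basis of $\Omega_{X'}$. This proves (a).

Each ideal blown up is locally $(1)$, $S_i$ or $S_i+(u)$. Inductively it pulls back to a nonzero monomial ideal on $P$, so (b) follows from (T). ∎

Likewise, every morphism of pairs lifts to a toroidal tower of its target after a toroidal tower on its source.

**Lemma 2.2 (base change).** *For every tower $B'\to B$ there is a tower $\pi:X'\to X$, composed of toroidal towers and blowups of absolute thick centers, such that $X'\to B'$ is log smooth and $\Omega_{X'/B'}=\pi^*\Omega_{X/B}$.*

*If $P\to X$ is a morphism of pairs and $P\to B$ lifts to a morphism of pairs $P\to B'$, then $P\to X$ lifts to $X'$ after a toroidal tower on $P$.*

*Proof.* It suffices to treat one blowup. Let its ideal be $\mathfrak c=(y_1,\dots,y_r,t_1,\dots,t_s)$, with the $t_j$ boundary equations. Resolve $(t_1,\dots,t_s)\mathcal O_X$ by (T). If $r>0$, log smoothness shows that $\mathfrak c\mathcal O_X$ is now an absolute thick center, and we blow it up.

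The resulting $X'$ maps to $B'$. By (1), bases of $\Omega_{B'}$ and $\Omega_{X'}$ arise from compatible bases of $\Omega_B$ and $\Omega_X$ by dividing the same forms $dy_i$ by the same $e$. This gives the first assertion. The second follows from Lemma 2.1(b). ∎

### Sequences

A *neutral step* is a base change, possibly trivial, followed by a toroidal tower. A *sequence* $X'/B'\to X/B$ is a composite of neutral steps and blowups of thick centers. Both $X'\to X$ and $B'\to B$ are then towers.

The *scale* $\varepsilon$ of a sequence is the product of the pullbacks of its thick centers, not counting those inside base changes. It is an invertible monomial ideal.

For an ideal $I$, put $DI=I+\mathcal D(I)$ and $D^\infty I=\bigcup_jD^jI$. For a monomial $\mu$ we have $D(\mu I)=\mu DI$. Formula (1) and induction on $j$ give
$$\varepsilon\mathcal D_{X/B}\subset\mathcal D_{X'/B'},\qquad \varepsilon^j(D^jI)\mathcal O_{X'}\subset D^j(I\mathcal O_{X'}).\tag{2}$$
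For neutral steps, $D$ commutes with pullback.

Let $T$ be an ideal. A *$T$-sequence* is a sequence in which each thick center contains the current *transform* $T'=\varepsilon^{-1}T\mathcal O_{X'}$. It is also a $T_1$-sequence for every $T_1\subset T$.

Let $H$ be a closed submanifold of an open set $U$, containing the scheme $V(T)\cap U$. If locally $H=V(x)$, its transform under a $T$-sequence is $H'=V(x/\varepsilon)$. At each blowup the equations of $H$ extend to a presentation of the thick center. So Lemma 2.1 shows that $H'$ is a submanifold of the same codimension, containing $V(T')$ over $U$. The map $H'\to H$ is an open immersion on the interior. Formula (1) restricts to $H'$, so (2) holds for $H'\to H$.

## 3. Order and cleaning

An ideal $I$ is *clean* at $p$ if $D^\infty I$ is resolved there. Its *order* is then
$$\nu_p(I)=\min\{d:(D^dI)_p=(D^\infty I)_p\}.$$
Thus $\nu_p(I)=0$ exactly when $I$ is resolved at $p$. If $D^\infty I=(\mu)\ne0$, put $I^\circ=\mu^{-1}I$. If $I=0$, put $I^\circ=(1)$. Cleanliness is an open condition. Neutral steps preserve cleanliness and order.

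A *frame* at $p$ is a tuple $z$ of regular monomials such that the $d\log z_i$ form a basis of $\Omega$. One can choose it among the boundary equations and the units $1+x$. The dual derivations $\partial_i$ commute.

**Lemma 3.1.** *Let $I$ be an ideal on a submanifold $H\subset X$. There is a nonzero ideal $\mathfrak b$ on $B$ with the following property: after any neutral step making $\mathfrak b$ invertible monomial on the base, a further toroidal tower makes $I$ clean.*

*If $\partial X$ is the preimage of $\partial B$ and $I$ is a boundary ideal, then $\mathfrak b$ can be taken to be a boundary ideal.*

*Proof.* We may work near one point $p\in H$, since we can extend finitely many local ideals $\mathfrak b$ to $B$ and multiply them. Assume $I\neq0$. Choose a frame $z$ on $H$. Choose an affine neighborhood $B_0$ of the image of $p$, with boundary coordinates $t_j$ and further coordinates $y_l$. Put $t=\prod t_j$ and $A=\mathcal O(B_0)[t^{-1},z^{\pm1}]$.

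*Step 1: $I_p$ is generated by elements integral over $A$.* The forms $d\log z_i$, $d\log t_j$, $dy_l$ are a basis of $\Omega_H\otimes k(p)$. Let $G$ be the group of Laurent monomials in the $z_i$ and $t_j$, and let $u_1,\dots,u_a$ be the boundary equations at $p$.

Taking residues shows that the exponent map $G\to\mathbb Z^a$ has finite cokernel. Its kernel $G_0$ consists of units. The differentials of these units, together with the $dy_l$, span the cotangent space of the stratum through $p$.

Choose $w_i\in G$ equal to a unit times a positive power of $u_i$. Then $H\to\operatorname{Spec}\mathcal O(B_0)[w,G_0]$ is defined and quasi-finite at $p$. By Zariski's Main Theorem [St, Tag 00Q9], $\mathcal O_{H,p}$ is a localization of a ring integral over $\mathcal O(B_0)[w,G_0]\subset A$. This proves Step 1.

*Step 2: two observations.* First, let $h=\sum c_\gamma z^\gamma\in A$. Its terms are joint eigenvectors of the $\partial_i$ with distinct eigenvalues. So the fractional ideal $D^\infty(h)$ is generated by these terms.

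Second, let $h=gg_1\ne0$, with both factors regular on the interior. If $h$ is clean, then so is $g$. Indeed, after removing monomial factors we may suppose that $g$ and $g_1$ are regular and prime to the boundary. Then $D^\infty(h)=(1)$, and $D^\infty(h)\subset D^\infty(g)$.

*Step 3: the general case.* Let $g\ne0$ be one of the generators from Step 1. Let $P$ be a monic polynomial over $A$ of least degree $q$ with $P(g)=0$. Then $h=P(0)$ is a nonzero multiple of $g$ on the interior. Choose $\mathfrak b$ so that the nonzero coefficients $c_\gamma$ of $h$ become monomials. By (T) and Step 2, $h$ and then $g$ become clean. Once this is done for every generator, $D^\infty I$ is monomial, and (T) resolves it.

*Step 4: the boundary case.* Choose $\tau=t^N\in I$, and put $h_i=P(i\tau)$ for $0\le i\le q$. By Vandermonde, $\tau^q$ lies in $K=\sum_iD^\infty(h_i)$. Since $t$ vanishes on the whole boundary, for large $M$ we get
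$$K=\sum(c_\gamma,t^M)z^\gamma,$$
summed over the terms of all the $h_i$. After clearing powers of $t$, each $(c_\gamma,t^M)$ is a boundary ideal on $B_0$. Let $\mathfrak b$ be their product, taken over all generators $g$.

After the neutral step and a toroidal tower, $K$ is invertible monomial. At each point it therefore equals some $D^\infty(h_i)$. Since $g-i\tau$ divides $h_i$ on the interior, $g-i\tau$ is clean there. Hence $D^\infty(g,\tau)$ is monomial, and we finish as before. ∎

By (H), finitely many ideals on submanifolds can thus be made clean by neutral steps. We call this *cleaning*.

## 4. Taylor expansion

Let $R$ be a completed local ring of a pair that is log smooth over $B$, or over a tower over $B$. A *germ* is a local homomorphism $a:\mathcal O_{X,p}\to R$ over $B$ that sends monomials to monomials. Germs extend to completions and pull back relative logarithmic forms.

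For an ideal $\mathfrak t\subset\mathfrak m_R$, write $b\equiv a\pmod{\mathfrak t}$ if $b(g)-a(g)\in\mathfrak t$ for all $g$, and $b(u)/a(u)\in1+\mathfrak t$ for all monomials $u$. Fix a frame $z$ at $p$.

**Lemma 4.1.** *(a) The germs $b\equiv a\pmod{\mathfrak t}$ are exactly the maps*
$$b(g)=\sum_\alpha\frac{h^\alpha}{\alpha!}\,a(\partial^\alpha g),\qquad h_i\in\mathfrak t.\tag{3}$$

*(b) Let $\omega$ be a closed form with coefficients in an ideal $J$. For such $b$, we have $b^*\omega-a^*\omega=dg$ for some $g\in\sum_{j\ge0}\mathfrak t^{j+1}a(D^jJ)$.*

*Proof.* (a) By the Leibniz rule, (3) defines a germ congruent to $a$. It sends $z_i$ to $a(z_i)\exp h_i$.

Conversely, given $b$, put $h_i=\log(b(z_i)/a(z_i))$ and let $b_1$ be the germ (3). Suppose $b\equiv b_1\pmod{\mathfrak q}$. Then $dg\mapsto b(g)-b_1(g)$ and $d\log u\mapsto b(u)/b_1(u)-1$ define a linear map $\Omega\to\mathfrak q/\mathfrak q^2$. It kills the basis $d\log z_i$, so $b\equiv b_1\pmod{\mathfrak q^2}$. Iterating gives $b=b_1$.

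(b) Write $\omega=\sum\omega_i\,d\log z_i$. Since $\omega$ is closed, $\omega_\alpha=\partial^{\alpha-e_i}\omega_i$ does not depend on the choice of $i$ with $\alpha_i>0$. Put $g=\sum_{\alpha\ne0}h^\alpha a(\omega_\alpha)/\alpha!$. Then
$$dg=\sum_i b(\omega_i)\,dh_i+\sum_i\bigl(b(\omega_i)-a(\omega_i)\bigr)a^*d\log z_i=b^*\omega-a^*\omega.\qquad∎$$

**Lemma 4.2.** *Let $X'\to X$ be a sequence with scale $\varepsilon$. Let $a':\mathcal O_{X',p'}\to R$ be a germ, with restriction $a$ to $\mathcal O_{X,p}$. Every germ $b\equiv a\pmod{\varepsilon\mathfrak t}$, with $\mathfrak t\subset\mathfrak m_R$, extends to a germ $b'\equiv a'\pmod{\mathfrak t}$. The same holds for transforms of submanifolds.*

*Proof.* By (2), the operators $\varepsilon^{|\alpha|}\partial^\alpha$ preserve $\mathcal O_{X'}$ and every monomial ideal. With $h$ as in (3), put
$$b'(g)=\sum_\alpha\frac{(h/\varepsilon)^\alpha}{\alpha!}\,a'(\varepsilon^{|\alpha|}\partial^\alpha g).$$
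The series converges, and it is multiplicative by the Leibniz rule. It agrees with $a'$ on the base, is congruent to $a'$, and extends $b$. ∎

**Lemma 4.3.** *Let $p\in V(T)$, and let $H=V(x_1,\dots,x_r)$ be a submanifold containing $V(T)$ near $p$. Let $a:\widehat{\mathcal O}_{X,p}\to R=\widehat{\mathcal O}_{H,p}$ be the quotient map. Let $\tilde x_1,\dots,\tilde x_r\in T\widehat{\mathcal O}_{X,p}$ be independent.*

*(a) There is a germ $b\equiv a\pmod{a(T)R}$ inducing an isomorphism $\widehat{\mathcal O}_{X,p}/(\tilde x)\to R$.*

*(b) Every such $b$ satisfies $b(S)R=a(S)R$ for all ideals $S\supset T$.*

*Proof.* (a) After a constant linear change of the $\partial_i$, both $(\partial_ix_j)_{i,j\le r}$ and $(\partial_i\tilde x_j)_{i,j\le r}$ are invertible at $p$. By the formal implicit function theorem, the equations $b(\tilde x_j)=0$ have a solution (3) with $h_1,\dots,h_r\in a(T)R$ and the other $h_i$ zero.

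On tangent spaces, $b$ is the projection from $V(x)$ to $V(\tilde x)$ along the common complement spanned by $\partial_1,\dots,\partial_r$. So it induces an isomorphism.

(b) We have $b(T)R\subset a(T)R$. In
$$\widehat{\mathcal O}_{X,p}/T\xrightarrow{\,b\,}R/b(T)R\longrightarrow R/a(T)R,$$
the first map and the composite are isomorphisms. Hence $b(T)R=a(T)R$. The congruence now gives the claim for $S$. ∎

When $\tilde x$ defines a submanifold $\tilde H$, we call such an isomorphism $\widehat{\mathcal O}_{\tilde H,p}\to\widehat{\mathcal O}_{H,p}$ a *$T$-identification*. By (b), inverses and composites of $T$-identifications are $T$-identifications. They preserve the base and the boundary, so they commute with $D$.

Under a $T$-sequence, a $T$-identification lifts to a $T'$-identification at every $p'\in V(T')$ over $p$. Indeed, Lemma 4.2 lifts both it and its inverse, and the lifts kill the equations of the transformed submanifolds. They are mutually inverse because $H'\to H$ and $\tilde H'\to\tilde H$ are birational near $p'$.

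## 5. Blowing up without raising the order

### Objects and data

An *object* on a submanifold $H$ is a couple $F=(I,\mathcal M)$. Here $I$ is an ideal, and $\mathcal M\subset\Omega_{H/B}$ is locally of the form $I\Omega_{H/B}+\sum\mathcal O_H\omega_j$ with the $\omega_j$ closed.

The *content* $c(F)$ is the ideal generated by $I$ and the coefficients of the forms in $\mathcal M$. We identify an ideal $I$ with the object $(I,I\Omega_{H/B})$. To pull back an object, pull back $I$ and the $\omega_j$. Content commutes with neutral steps.

A *datum* $\mathbf F$ of rank $r$ consists of an ideal $T\subset\mathcal O_X$ and finitely many *charts* $(H_\alpha,F_\alpha)$ satisfying the following conditions.

- $H_\alpha$ is a closed submanifold of codimension $r$ in an open set $U_\alpha$, and contains the scheme $V(T)\cap U_\alpha$.
- The $U_\alpha$ cover $V(T)$, and $F_\alpha=(I_\alpha,\mathcal M_\alpha)$ is an object on $H_\alpha$.
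- At each point of $V(T)\cap U_\alpha\cap U_\beta$, some $T$-identification carries $F_\beta$ to $F_\alpha$.

Under a $T$-sequence, transform $T$ and the $H_\alpha$ as in §2, and pull back the $F_\alpha$. By the end of §4, the result is a datum.

A datum is *clean* if the $c(F_\alpha)$ are clean along $V(T)$, and either all $F_\alpha$ are ideals or all $I_\alpha$ are resolved along $V(T)$. Its order $\nu_p=\nu_p(c(F_\alpha))$ at $p\in V(T)$ is then independent of $\alpha$. It is *resolved* if it is clean and $\nu=0$ on $V(T)$.

A $T$-sequence with scale $\varepsilon$ is *harmless* for a clean datum if the transformed datum is clean and the following holds. Let $p'\in V(T')$ lie over $p$. In any chart, put $J=c(F_\alpha)$ and $J'=c(F'_\alpha)$. Then $\nu_{p'}\le\nu_p$, and
$$\nu_{p'}=\nu_p=d>0\quad\Longrightarrow\quad D^{d-1}(J^\circ)\,\mathcal O_{H'_\alpha,p'}\subset\varepsilon\,D^{d-1}(J'^\circ).\tag{4}$$

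Condition (4) says that maximal contact persists while the order stays constant. Neutral steps are harmless, and composites of harmless sequences are harmless. A harmless sequence keeps a resolved datum resolved.

### Derived data

Let $\mathbf F$ be a clean datum of rank less than $r$, and let $S\supset T$ be a thick center of rank $r$. On a chart $(H,F)$, with $F=(I,\mathcal M)$ and $J=c(F)$, define
$$N_i=\sum_{j\ge0}S^jD^{i+j}J,\qquad I^\natural=I+SN_0,$$
$$F^\natural=\bigl(I^\natural,\ \mathcal M+I^\natural\Omega_{H/B}+\mathcal O_H\,d(SN_0)\bigr).$$

For every chart, cover $V(S)\cap H$ by finitely many submanifolds $L=V(x)\subset H$ coming from presentations $S=(x,m)$. The *derived data* of $\mathbf F$ along $S$ have ideal $S$ and rank $r$. They are:

- for each $0\le i\le\max\nu$, the family $(L,N_i|_L)$;
- unless all $F_\alpha$ are ideals, also the family $(L,F^\natural|_L)$.

**Lemma 5.1.** *These families are data.*

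*Proof.* Let $a,b:\mathcal O_{H,p}\to R$ be germs at $p\in V(S)$ with $b\equiv a\pmod{a(S)R}$. By (3), $b(S)\subset a(S)R$ and $b(D^jJ)\subset a(N_j)R$. Also $S^jN_{i+j}\subset N_i$. Together with Lemma 4.1(b), this gives, for closed $\omega\in\mathcal M$,
$$b(N_i)\subset a(N_i)R,\qquad b^*\omega-a^*\omega\in d\bigl(a(SN_0)R\bigr).\tag{5}$$

Whenever $F^\natural$ is used, $I$ is resolved at $p$, so $b(I)R=a(I)R$. Hence $b^*F^\natural\subset a^*F^\natural$. If $b(S)R=a(S)R$, symmetry shows that $a$ and $b$ give the same pullbacks of $N_i$ and of $F^\natural$.

Now take $L\subset H_\alpha$ and $\tilde L\subset H_\beta$ through $p$. The given $T$-identification of $H_\beta$ with $H_\alpha$ preserves $S$, and hence $N_i$ and $F^\natural$. It carries the equations of $\tilde L$ to independent elements of $S\widehat{\mathcal O}_{H_\alpha,p}$. Compose it with the map of Lemma 4.3(a) for $L\subset H_\alpha$ and the ideal $S$. The result is an $S$-identification of $\tilde L$ with $L$. By Lemma 4.3(b) and the previous paragraph, it matches the derived objects. ∎

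**Lemma 5.2 (key lemma).** *Let $X_1\to X$ be an $S$-sequence that is harmless for $\mathbf F$ and resolves its derived data. The transform $S_1$ of $S$ is a thick center. After blowing up $S_1$ and performing a toroidal tower, the composite $X_2\to X$ is harmless for $\mathbf F$.*

*Proof.* Let $\varepsilon_1$ be the scale of $X_1\to X$. If $S=(x,m)$, then $S_1=(x/\varepsilon_1,m/\varepsilon_1)$, which is a thick center. The scale of $X_2\to X$ is $\varepsilon=S\mathcal O_{X_2}$.

Away from $V(S_1)$, the map $X_2\to X_1$ is neutral. So consider $p_1\in V(S_1)$ over a point $p$ of a chart $(H,F)$. Choose $L\subset H$ through $p$, and write $H_1,H_2,L_1$ for the transforms. We may assume $J\ne0$. Put $d=\nu_p$ and $J=\mu J^\circ$. From now on, $x$ denotes the equations of $L$ in $H$, and $x'=x/\varepsilon_1$.

*Step 1: a retraction.* Let $a:\mathcal O_{H,p}\to R=\widehat{\mathcal O}_{H,p}$ be the inclusion. By (3) and the implicit function theorem, there is a germ $b\equiv a\pmod{(x)}$ with $b(x)=0$. Applying (3) with $a$ and $b$ exchanged gives $D^jJ\subset\sum_i(x)^i\,b(D^{i+j}J)R$. Together with (5), this yields
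$$N_0R=\sum_{i\le d}S^i\,b(N_i)R.\tag{6}$$
The sum stops at $d$ because $N_i=(\mu)$ for $i\ge d$.

Put $R_1=\widehat{\mathcal O}_{H_1,p_1}$. By Lemma 4.2, $b$ extends to a germ $b_1:\mathcal O_{H_1,p_1}\to R_1$ congruent to the inclusion modulo $(x')$. It kills $x'$. So $b_1$ is restriction to $L_1$ followed by a section $\sigma$ of $R_1\to\widehat{\mathcal O}_{L_1,p_1}$. This section preserves each monomial up to a unit.

*Step 2: $N_0$ becomes monomial.* By hypothesis, at $p_1$ we have $N_i\mathcal O_{L_1}=(\mu_i)$, where each $\mu_i$ is a monomial or zero. Hence $b(N_i)R_1=(\mu_i)$. At each $p_2\in H_2$ over $p_1$, formula (6) and faithful flatness give
$$N:=N_0\mathcal O_{H_2}=\sum_{j\le d}\varepsilon^j(D^jJ)\mathcal O_{H_2}=(\mu_0,\varepsilon\mu_1,\dots,\varepsilon^d\mu_d).\tag{7}$$

If $F^\natural$ is used, let $(\lambda)$ be the content of its pullback to $L_1$ at $p_1$. This is also a monomial or zero. Only finitely many exponent vectors occur as $p_1$ and the charts vary. By (T), we may therefore assume that $N$ is invertible and that $(\lambda)$ and $\varepsilon N$ are locally comparable.

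*Step 3: the new content.* Let $J_2$ be the content of the pullback of $F$ to $H_2$. We claim that at $p_2$ either $J_2$ is resolved, or
$$\kappa J\mathcal O_{H_2}\subset J_2\subset\kappa N\qquad\text{with }\kappa=1\text{ or }\kappa=\varepsilon.\tag{8}$$
If all $F_\alpha$ are ideals, (8) holds with $\kappa=1$.

Otherwise, (2) gives $\varepsilon J\subset J_2$. Since $\varepsilon N$ is monomial, $d(\varepsilon N)\subset\varepsilon N\Omega$. By (5), the pullbacks of $F$ and of $b^*F^\natural$ to $\widehat{\mathcal O}_{H_2,p_2}$ therefore agree modulo $\varepsilon N$.

Take a basis of the relative forms on $L_1$ and apply $\sigma^*$. Together with the $dx'_i$, this gives a basis of the relative forms on $R_1$. By (1), it gives a basis on $H_2$ once the $dx'_i$ are divided by $\varepsilon/\varepsilon_1$. Thus the pullback of $b^*F^\natural$ still has content $(\lambda)$ on $H_2$. We obtain
$$J_2+\varepsilon N=(\lambda)+\varepsilon N.$$
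If $\lambda\in\varepsilon N$, then (8) holds with $\kappa=\varepsilon$. If not, then $\varepsilon N\subset\lambda\mathfrak m_{p_2}$, and $J_2=(\lambda)$ by Nakayama's lemma. This proves the claim.

*Step 4: the order.* If $J_2$ is resolved, there is nothing to check. Assume (8). Since $N$ is invertible, (7) shows that $N=\varepsilon^j(D^jJ)\mathcal O_{H_2}$ at $p_2$ for some $j\le d$. By (2) and (8),
$$\kappa N\subset D^jJ_2\subset D^\infty J_2\subset\kappa N.$$
So $J_2$ is clean, of order at most $j$.

If its order is $d>0$, then $j=d$ and $N=(\varepsilon^d\mu)$. Hence $J_2^\circ\supset\varepsilon^{-d}J^\circ$. Formula (2) now gives $\varepsilon D^{d-1}(J_2^\circ)\supset D^{d-1}(J^\circ)$, which is (4). ∎

## 6. The relative resolution theorem

An ideal $T$ has *rank at least $r$* if it contains $r$ independent functions at each point of $V(T)$. By Lemma 4.3, the resulting charts $(V(x),T|_{V(x)})$ form a datum of rank $r$. We call it the *tautological datum*. If a $T$-sequence resolves this datum, then $T'$ is a thick center of rank $r$.

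**Proposition 6.1.** *The following statements hold.*

**P(r)**, *for $r\ge1$. Let $T$ have rank at least $r$. Let $\mathbf E_1,\dots,\mathbf E_q$ be clean data of rank less than $r$, with ideals contained in $T$. There is a $T$-sequence, harmless for all $\mathbf E_j$, with $T'=(1)$.*

**Q(r)**, *for $r\ge0$. Let $\mathbf F$ be a datum of rank $r$ with ideal $T$. Let $\mathbf E_1,\dots,\mathbf E_q$ be clean data of rank at most $r$, with ideals contained in $T$. There is a $T$-sequence, harmless for all $\mathbf E_j$, that resolves $\mathbf F$.*

*Proof.* Sequences preserve the relative dimension. If $r$ exceeds it on every component, P(r) is trivial, because $V(T)$ is empty. We argue by descending induction.

*P(r+1) implies Q(r).* It suffices to treat clean $\mathbf F$. Indeed, a datum of ideals can be cleaned by Lemma 3.1. For a general datum, we first resolve the datum of ideals $(H_\alpha,I_\alpha)$ and then clean the contents.

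Let $d$ be the maximum of $\nu$ on $V(T)$, and suppose $d>0$. The images of the ideals $D^{d-1}(c(F_\alpha)^\circ)$ in $\mathcal O_X/T$ agree on overlaps, because $T$-identifications induce the identity modulo $T$. Let $T^+\supset T$ be the ideal that they define.

Its zero set is the locus $\nu=d$. There, $D^d(c(F_\alpha)^\circ)=(1)$. So $D^{d-1}(c(F_\alpha)^\circ)$ contains a function with nonzero differential on $H_\alpha$. Thus $T^+$ has rank at least $r+1$.

Apply P(r+1) to $T^+$ and the list $\mathbf E_1,\dots,\mathbf E_q,\mathbf F$. The pullback of $T^+$ is then $(\varepsilon)$. So near $V(T')$ on $H'_\alpha$,
$$(\varepsilon)=\varepsilon T'+D^{d-1}(c(F_\alpha)^\circ)\,\mathcal O_{H'_\alpha}.$$
If some $p'\in V(T')$ still had order $d$, then (4) would put the right side inside $\varepsilon\mathfrak m_{p'}$, which is impossible. So the maximal order has dropped. Repeating this step proves Q(r).

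*Q(r) implies P(r), for $r\ge1$.* First resolve the tautological datum of $T$ by Q(r). We may now assume that $T=S$ is a thick center of rank $r$.

Form the derived data of all the $\mathbf E_j$ along $S$. They are finitely many data of rank $r$. Resolve them one at a time by Q(r). At each application, require harmlessness for the $\mathbf E_j$ and for the derived data already resolved.

Finally, blow up the transform of $S$. The new transform is $(1)$. By Lemma 5.2, after a toroidal tower the composite is harmless for every $\mathbf E_j$. ∎

Applying Q(0) with $T=0$ and the single chart $X$ gives our main tool.

**Theorem 6.2.** *Let $X\to B$ be log smooth and $F$ an object on $X$. There is a sequence $X'/B'\to X/B$ such that the pullback of $F$ has resolved content.*

## 7. Proof of Theorem A

**Proposition 7.1 (adding a coordinate).** *Let $Z\to B$ be log smooth. Let $y:Z\to\mathbb P^1$ be a morphism that is transcendental over $k(B)$ on every component. There are towers $Z'\to Z$ and $B^+\to B\times\mathbb P^1$ such that $Z'\to B^+$ is a log smooth morphism.*

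Here $\mathbb P^1$ has empty boundary.

*Proof.* *Step 1: resolve the differential.* Apply Theorem 6.2 to $(0,y^*\Omega_{\mathbb P^1})$. We may assume that its content $\Lambda$ is invertible monomial.

*Step 2: choose the blowups of the target.* Put $C=B\times\mathbb P^1$ and $W=Z\times\mathbb P^1$, so that $W\to C$ is log smooth. Let $\Gamma\subset\mathcal O_W$ be the ideal of the graph of $y$, and put $K=\Gamma+\Lambda\mathcal O_W$.

Near the graph, $\Gamma$ is generated by $\xi=\eta\circ y-\eta$, where $\eta$ is a local coordinate on $\mathbb P^1$. The derivatives of $\xi$ relative to $C$ generate $\Lambda$. So $DK=K$ relative to $C$.

Let $\mathfrak b\subset\mathcal O_C$ be the ideal given by Lemma 3.1 for $K$. By Theorem 6.2 there is a sequence
$$C_n/B_n\to\dots\to C_0/B_0=C/B$$
that makes $\mathfrak b$ invertible monomial. Let $\varepsilon_i$ be the scale of $C_i\to C$. Since the relative dimension is one, $\Omega_{C_i/B_i}$ is locally generated by $d\eta/\varepsilon_i$. By the choice of $\mathfrak b$, there is a neutral step $W_n/C_n\to W/C$ that makes $K$ invertible monomial.

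*Step 3: lift this sequence to $Z$.* Let $Z_0$ be a base change of $Z$ to $B_n$. We construct sequences $Z_i/B_i^*\to Z_0/B_n$ with morphisms of pairs $Z_i\to C_i$. Let $\Lambda_i$ be the content of the pullback of $\Omega_{C_i/B_i}$ in $\Omega_{Z_i/B_i^*}$. We arrange that, at each point,
$$\Lambda_i=(1)\qquad\text{or}\qquad\Lambda_i=\varepsilon_i^{-1}\Lambda.\tag{9}$$

A neutral step on $C_i$ lifts by Lemma 2.2, and (9) is preserved.

Suppose instead that $C_{i+1}\to C_i$ is the blowup of a thick center $S$, locally $(v,m)$. Put $I=S\mathcal O_{Z_i}$, and clean it. Write $\Lambda_i=(\lambda)$. Over $V(S)$, the form $dv$ generates $\Omega_{C_i/B_i}$. Hence
$$D^\infty I=DI=(v,m,\lambda).$$

At a zero of $I^\circ$, neither $v$ nor $m$ generates this invertible ideal, so $\lambda$ does. There $x=v/\lambda$ vanishes, and $dx=dv/\lambda-x\,d\log\lambda$ is nonzero. Thus $I^\circ=(x,m/\lambda)$ is a thick center of rank one. Blow it up. Then $I$ becomes an invertible monomial ideal $e$, and by Lemma 2.1(b) a toroidal tower gives $Z_{i+1}\to C_{i+1}$.

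Away from $V(I^\circ)$, the modification of $Z_i$ is neutral, so $\Lambda_{i+1}=e^{-1}\Lambda_i$. This preserves (9), since $\Lambda_i=(1)$ forces $e=(1)$.

Over $V(I^\circ)$, write $e=\lambda e_0$. Then
$$dv/e=dx/e_0+(x/e_0)\,d\log\lambda.$$
In the basis given by (1), the coefficient of $dx/e_0$ is congruent to $1$ modulo $x$, and so is a unit. Hence $\Lambda_{i+1}=(1)$ there. This proves (9).

*Step 4: $\Lambda_n=(1)$.* By Lemma 2.2, after a toroidal tower the graph map $Z_n\to W$ lifts to $\gamma:Z_n\to W_n$. Let $z\in Z_n$, and now write $\Lambda=(\lambda)$.

At $\gamma(z)$ the ideal $K=(\xi,\lambda)$ is invertible. Since $\gamma^*\xi=0$ and $\gamma^*\lambda\neq0$, it is generated by $\lambda$. So $\xi/\lambda$ is regular there. Each term on the right of
$$\frac{d\eta}{\lambda}=\frac{d(\eta\circ y)}{\lambda}-d\Bigl(\frac{\xi}{\lambda}\Bigr)-\frac{\xi}{\lambda}\,d\log\lambda$$
is then a section of $\Omega_{W_n/B_n}$. But $d\eta/\varepsilon_n$ spans a subbundle of this sheaf, because $W_n\to C_n$ is log smooth. Hence $\varepsilon_n/\lambda$ is regular at $\gamma(z)$, and so at $z$. By (9), $\Lambda_n=(1)$.

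Let $B^+$ be a base change of $C_n$ to $B_n^*$. By Lemma 2.2, a toroidal tower $Z'\to Z_n$ maps to $B^+$. Both are log smooth over $B_n^*$, and $\Omega_{B^+/B_n^*}$ pulls back to a subbundle of $\Omega_{Z'/B_n^*}$. So $Z'\to B^+$ is log smooth. ∎

**Lemma 7.2.** *Let $f:X\to Y$ be as in Theorem A. Suppose that towers $X'\to X$ and $Y'\to Y$ are log smooth over a pair $B$, through a finite extension $k(B)\subset k(Y)$ and the inclusion $k(Y)\subset k(X)$. After neutral steps on $X'\sqcup Y'$, the map induced by $f$ is a log smooth morphism.*

*Proof.* Let $\mathfrak a$ be the ideal given by (L) for $Y'\to Y$. Derivations over $k(B)$ kill $k(Y)$, so $\mathfrak a\mathcal O_{X'}$ is stable under $D$. Cleaning therefore makes it invertible monomial. Denote the result by $X''\sqcup Y''\to B''$.

By (L), $X''\to Y'$ is a morphism of pairs. By Lemma 2.2, it lifts to $Y''$ after a toroidal tower on $X''$. Since $\Omega_{Y''}$ is the pullback of $\Omega_{B''}$, the lift is log smooth. ∎

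*Proof of Theorem A.* Choose a transcendence basis $y_1,\dots,y_s$ of $k(Y)$ over $k$. By (H), after a tower the $y_i$ are morphisms from $Z=X\sqcup Y$ to $\mathbb P^1$. Start with $B$ a point, and apply Proposition 7.1 to $y_1,\dots,y_s$ in turn. Then apply Lemma 7.2. ∎

## 8. Proof of Theorem B

We run the same construction over coordinate charts of $Y$ and extend each blowup globally. This uses two properties of the construction.

### It can stay in the boundary

Suppose that $B$ is a point, or that $\partial Z$ is the preimage of $\partial B$. In Theorem 6.2, applied to $Z\to B$, let $F$ be a boundary ideal, or an object $(0,\mathcal M)$ whose content is a boundary ideal.

Then every content and every thick center arising in §6 is a boundary ideal. This follows inductively from
$$T^+|_H\supset c(F)^\circ,\qquad N_i\supset c(F),\qquad I^\natural\supset S\,c(F),$$
since boundary ideals restrict to boundary ideals on submanifolds. By Lemma 3.1 and (H), all base changes can be taken along boundary towers. So all towers are boundary towers, and the assumption on $\partial Z$ persists.

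The same conclusion holds for Proposition 7.1 when $\partial Z$ is the preimage of $\partial B$ and $Z^\circ\to B\times\mathbb P^1$ is smooth. In that case $\Lambda$, $K$, $\mathfrak b$ and the thick centers on the $C_i$ are boundary ideals. Under the same assumption on boundaries, it also holds for Lemma 7.2 when $Y'\to Y$ is a boundary tower.

### It can preserve a given log smooth map

Let $Z=X\sqcup Y$, let $U\subset X$ be open, and let $\varphi:U\to Y$ be a log smooth morphism over $B$.

Call an ideal or object on $Z$ *compatible* if its restriction to $U$ is the pullback of its restriction to $Y$. Call a datum compatible if its ideal $T$ is compatible and, near each point of $V(T)\cap U$, one of its charts is the pullback of one of its charts on $Y$.

Perform a toroidal tower on $Z$, or blow up a compatible absolute thick center. By Lemma 2.1(b), $\varphi$ lifts to the preimage of $U$ after a further toroidal tower on $X$. The lift is log smooth by (1), exactly as in Lemma 2.2.

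We insert these extra toroidal towers after every operation. Inserting toroidal towers before or after the blowup of a thick center does not affect any earlier proof. They are neutral steps, they take thick centers to thick centers, and morphisms of pairs lift through them.

Since $\varphi^*\Omega_{Y/B}$ is a subbundle of $\Omega_{U/B}$, pullback by $\varphi$ commutes with $D$ and with content. It also takes submanifolds to submanifolds. It therefore preserves cleanliness and order, and commutes with the formation of $T^+$, $N_i$, $F^\natural$ and transforms. When forming tautological or derived data, we include the pullbacks of the charts chosen on $Y$.

By induction through §6, compatible input then produces only compatible data and compatible thick centers. The thick centers used in base changes are pulled back from the base. Those in Step 3 of Proposition 7.1 have the form $I^\circ$, with $I$ pulled back from $C_i$. They are compatible too.

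Thus, for compatible input, all the constructions of §§6–7 keep $\varphi$ a log smooth morphism.

### Extending thick centers

**Lemma 8.1.** *Keep this notation, with the base a point. Let $Z_0=X_0\sqcup Y_0$ be open in $Z$, with $U\cap X_0=\varphi^{-1}(Y_0)$. Let $S$ be a compatible thick center on $Z_0$ that is a boundary ideal.*

*There is a boundary tower on $Z$, toroidal over $Z_0$ and keeping $\varphi$ a log smooth morphism, after which $S$ extends to a compatible thick center that is a boundary ideal.*

*Proof.* Assume $S\ne(1)$, and let $r$ be its rank. Extend $S|_{Y_0}$ to a boundary ideal on $Y$. Glue its pullback to $U$ with $S|_{X_0}$, and extend the result to a boundary ideal on $X$. This gives a compatible boundary ideal $T_0$ extending $S$.

Suppose that $T_j$ is such an extension, of rank at least $j$, where $0\le j\le r$. Take its tautological datum of rank $j$. For $j=0$, take instead the datum with ideal $0$ and single chart $(Z,T_0)$. Clean this datum. Over a point, cleaning uses only toroidal towers.

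Suppose $j<r$. On $Z_0$, the order is at most $1$, and it equals $1$ exactly on $V(S)$. Perform the order reduction from the proof of Q(j) as long as the maximal order is at least $2$. Each $T^+$ used is $(1)$ on $Z_0$, so only toroidal blowups occur there. When the maximal order is $1$, the ideal $T_{j+1}=T^+$ has rank at least $j+1$ and restricts to $S$.

Suppose $j=r$. The order is $0$ on $Z_0$, so resolving the datum again uses only toroidal blowups there. Afterwards, the transform of $T_r$ is the required thick center. ∎

*Proof of Theorem B.* Cover $\partial Y$ by finitely many open sets $Y_\alpha$ with étale coordinates $u_1,\dots,u_s$, in which the boundary is $t=u_1\cdots u_a=0$ for some $a\ge1$. The map $(t,u_2,\dots,u_s)$ is étale on $Y_\alpha^\circ$.

Suppose we have boundary towers $X'\to X$ and $Y'\to Y$ such that $f$ induces a log smooth morphism $\varphi$ over an open set $V\subset Y$. Initially we take the trivial towers and $V=Y^\circ$. We show how to replace $V$ by $V\cup Y_\alpha$.

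Let $Z_0$ be the part of $Z=X'\sqcup Y'$ over $Y_\alpha$. The morphism $t:Z_0\to(\mathbb A^1,0)$ is log smooth. Indeed, it is smooth on the interior, and $d\log t$ has a nonzero residue at every boundary point. Also $\partial Z_0=t^{-1}(0)$.

On $Z_0$, apply Proposition 7.1 to $u_2,\dots,u_s$, and then apply Lemma 7.2. As shown above, this uses only toroidal towers and blowups of compatible absolute thick centers that are boundary ideals.

Carry out each operation on all of $Z$. Toroidal towers extend by taking closures of strata. Before each blowup of a thick center, extend that center by Lemma 8.1. Over $Z_0$, this only inserts a toroidal tower.

We obtain boundary towers on which $f$ induces a log smooth morphism over $Y_\alpha$. By compatibility, it remains a log smooth morphism over $V$. After finitely many rounds, $V=Y$. ∎

## 9. Proof of Corollary C

By [AKMW, Lemma 1.3.1], after smooth blowups away from $U$ we may assume that the birational map is a projective morphism. By (H) and (L), we may also assume that $X$ and $Y$ are pairs with interior $U$. Theorem B gives a projective birational log smooth morphism $f':X'\to Y'$, and both interiors are still $U$.

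Perform the barycentric toroidal tower on $Y'$, and a toroidal tower on $X'$ so that $f'$ lifts. All nonempty intersections of components of $\partial Y'$ are now connected. So the cone complex $\Sigma$ of $Y'$ is a fan of faces of an orthant $\mathbb R_{\ge0}^N$.

We have $K_{X'}+\partial X'=f'^*(K_{Y'}+\partial Y')$. Thus every exceptional divisor has log discrepancy zero, and so defines a monomial valuation of $Y'$. Choose an effective exceptional divisor $E$ with $-E$ relatively ample. For large $n$, the variety $X'$ is the blowup of the ideal $f'_*\mathcal O(-nE)$. This ideal is cut out by inequalities on monomial valuations, so it is monomial. Hence $X'$ is the toroidal modification given by a smooth subdivision $\Sigma'$ of $\Sigma$ [KKMS, Chapter II].

By [AP, Theorem 1.1], any two triangulations of a geometric complex with rational vertices have a common iterated stellar subdivision with rational vertices. Apply this to the slices of $\Sigma$ and $\Sigma'$ by the hyperplane $\sum x_i=1$. The resulting star subdivisions are weighted blowups of strata, which proves (1).

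If Oda's conjecture holds, apply it to $\Sigma$ and $\Sigma'$ instead. Ordinary star subdivisions are blowups of smooth strata, which proves (2). ∎
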